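\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}

\title{Universality for the singularities of the punctual Hilbert scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\Qbar{{\overline{\mathbb Q}}}
\def\Oc{{\mathcal O}}
\def\Ac{{\mathcal A}}
\def\Cc{{\mathcal C}}
\def\Ec{{\mathcal E}}
\def\Ic{{\mathcal I}}
\def\Jc{{\mathcal J}}
\def\IC{{\mathrm{IC}}}
\def\IH{{\mathrm{IH}}}
\def\Hnc{{(\CC^2)^{[n]}}}
\newcommand{\Spec}{\operatorname{Spec}}
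\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}

\begin{document}
\maketitle

\section*{Introduction}

This paper asks how complicated the singularities of the punctual Hilbert scheme of a smooth surface can be. We show that their local intersection cohomology contains, up to Tate twist, every simple Hodge structure that arises in algebraic geometry. We also show that rings of modular forms appear as singularities of the normalization in codimension two.

Write $P_n\subset \Hnc$ for the \emph{punctual Hilbert scheme}, the variety of length $n$ subschemes of $\CC^2$ supported at the origin. The reduced fibers of the Hilbert--Chow morphism of any smooth surface are products of the varieties $P_n$. We denote the ideal of $\xi\in P_n$ by $I_\xi\subset\CC[x,y]$.

Most of what is known about $P_n$ suggests that it is a tame space. Brian\c{c}on \cite{Briancon} proved that it is irreducible of dimension $n-1$, Iarrobino \cite{Iarrobino} that its Hilbert--Samuel strata are smooth, and Haiman \cite{Haiman} that it is Cohen--Macaulay. Ellingsrud and Str{\o}mme \cite{ES} paved it by affine spaces, so its cohomology is of Tate type. Its singularities are less well understood. Granger \cite{Granger} studied the singular locus. Bejleri and Stapleton \cite{BS} bounded the dimensions of the tangent spaces and computed them at monomial ideals. Tikhomirov \cite{Tikhomirov} proposed a model for $P_n$ built from flags of subschemes, which is smooth for $n\le 4$, and Gulbrandsen \cite{Gulbrandsen} showed that this model is singular for $n=5$. In higher dimensions, Erman \cite{Erman} and Jelisiejew \cite{Jelisiejew} proved forms of Vakil's Murphy's law \cite{Vakil} for Hilbert schemes of points.

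Being Cohen--Macaulay, $P_n$ cannot satisfy Murphy's law literally. We prove that it does so cohomologically. Let $\IH^*_\xi(P_n)$ be the local intersection cohomology at $\xi$ with rational coefficients. It is an invariant of the singularity, and it is a summand of the cohomology of the fiber over $\xi$ of every resolution. We say that a simple Hodge structure $V$ \emph{occurs} in a mixed Hodge structure $H$ if some Tate twist of $V$ is a subquotient of $H$.

\begin{thmA}
Let $V$ be a simple Hodge substructure of the rational cohomology of a smooth complex projective variety $X$. For all sufficiently large $n$ the following hold.
\begin{enumerate}
\item $V$ occurs in $\IH^*_\xi(P_n)$ for some $\xi\in P_n$ with homogeneous ideal.
\item If $X$ is defined over $\Qbar$, then $\xi$ can be taken monomial, and $V$ also occurs in the global intersection cohomology $\IH^*(P_n)$.
\end{enumerate}
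\end{thmA}

No other simple Hodge structures can occur, locally or globally, because $P_n$ has a projective resolution defined over $\QQ$.

The source of these Hodge structures is geometric. For $\xi\in P_n$ with homogeneous ideal, consider the locally closed subvariety
$$
B_\xi:=\{\eta\in P_n \mid \text{the top degree forms of elements of } I_\eta \text{ span } I_\xi\},
$$
with its reduced structure. We call $I_\xi$ a \emph{lex-segment} ideal if each of its graded pieces consists of all forms divisible by some power of $x$.

\begin{thmB}
Let $X$ be an irreducible complex variety. There is an integer $N$ such that, for all sufficiently large $n$, some $B_\xi\subset P_n$ has an open subset isomorphic to a dense open subset of $X\times\CC^N$. If $X$ is defined over $\Qbar$, then $I_\xi$ can be taken to be a lex-segment ideal, with the open sets and the isomorphism defined over $\Qbar$.
\end{thmB}

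Several closely related loci are affine spaces. This is so if one uses forms of lowest degree instead \cite{Iarrobino}, or lexicographic initial terms \cite{CV}, or if one drops the condition on the support \cite{BB}.

The values of $n$ in these theorems are very large. Our last result shows that nonrational singularities appear early. Let $M_*(\Gamma_1(m))$ be the graded ring of holomorphic modular forms for $\Gamma_1(m)$, and let $X_1(m)$ be the corresponding modular curve.

\begin{thmC}
Let $n\ge 7$, write $n=2a+3b$ with $b\in\{0,1\}$, and let $I_\xi=(y^2-x^3,\,x^ay^b)$. Then $P_n$ has one analytic branch at $\xi$ for each divisor $m>1$ of $n$. The normalization of this branch is the germ at the origin of
$$
\CC^{n-3}\times\Spec M_*(\Gamma_1(m)).
$$
Moreover $H^1(X_1(n))(-3)$ is a direct summand of $\IH^7(P_n)$.
\end{thmC}

\noindent For example, at $(y^2-x^3,x^4y)$ the normalization of $P_{11}$ is transversally a weighted cone over the elliptic curve $X_1(11)$. It follows that this normalization does not have rational singularities, and that no resolution of $P_{11}$ is paved by affine spaces.

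To prove Theorem B we encode $X$ in a line arrangement, following von Staudt and Mn\"ev \cite{Mnev}. We turn the arrangement into a plane curve $F=0$ in which each incidence becomes a high order contact between two branches at the origin. We then cut out a subscheme by $F$ and a function $G$ with very different orders of vanishing on the branches. The condition on top degree forms forces $F$ to stay reducible under deformation. The condition on the support then forces the contacts to persist. Indeed, if two branches on which $G$ has orders $a\neq a'$ met at a point $q\ne 0$ near the origin, then $|G(q)|$ would be comparable to both $|q|^a$ and $|q|^{a'}$.

To deduce Theorem A we regard $B_\xi$ as an attracting set for the scaling action. Here we follow the ideas of Kirwan \cite{Kirwan} and Braden \cite{Braden} on torus actions, and those of Weber \cite{Weber} on pure cohomology classes. For Theorem C we use the map from vector fields to tangent vectors studied in \cite{BS} to find a transversal slice. This slice parametrizes cubic curves with a torsion point.

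\section{The proof that Theorem B implies Theorem A}

In this section we pass from attracting sets to intersection cohomology. Varieties are reduced but may be reducible, and cohomology has rational coefficients. Let $\IC$ be the intersection complex of $P_n$, shifted so that it is the constant sheaf in degree $0$ on the smooth locus. Its stalk cohomology at $\xi$ is $\IH^*_\xi(P_n)$.

We recall the facts about mixed Hodge modules that we need \cite[\S\S 4.5--4.6]{Saito}. A complex $K$ has weights $\le 0$ if and only if $H^j(K_p)$ has weights $\le j$ for all $j$ and all points $p$. In that case $H^j_c(S,K)$ has weights $\le j$ for every locally closed $S$. The complex $\IC$ is pure of weight $0$, and it is a direct summand of $R\pi_*\QQ_Y$ for every resolution $\pi:Y\to P_n$.

\begin{lemma}\label{pure}
Let $S\subset P_n$ be locally closed, and let $U\subset S$ be a smooth connected open subset of dimension $d$. If $V\subset H^k(U)$ is a pure Hodge substructure of weight $k$, then $V(k-d)$ is a subquotient of $H_c^{2d-k}(S,\IC)$.
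\end{lemma}

\begin{proof}
Put $j=2d-k$. By Poincar\'e duality and polarizability, $V^\vee(-d)\cong V(k-d)$ is a quotient of $\Gr^W_jH^j_c(U)$. Composing $\QQ\to R\pi_*\QQ_Y$ with a projection to $\IC$ gives a map $\QQ\to\IC$ which is generically an isomorphism. It suffices to show that both maps
$$
H^j_c(U)\to H^j_c(S)\to H^j_c(S,\IC)
$$
have kernels of weights $\le j-1$.

The first kernel is a quotient of $H_c^{j-1}(S\setminus U)$, which has such weights. The second is a quotient of $H^{j-1}_c(S,K)$, where $K$ is the cone of $\QQ\to\IC$. The map $\QQ\to\IH^0_p(P_n)$ is injective for every $p$, since it is given by a section that is nonzero on a dense open set. So each $H^i(K_p)$ is a quotient of $\IH^i_p(P_n)$, and $K$ has weights $\le 0$.
\end{proof}

\begin{lemma}\label{local}
Let $T=\CC^*$ act diagonally on $\CC^2$, let $\xi\in P_n$ be a fixed point, and let $B=\{\eta\in P_n\mid\lim_{t\to0}t\cdot\eta=\xi\}$.
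\begin{enumerate}
\item Every simple Hodge structure which occurs in $H^*_c(B,\IC)$ occurs in $\IH^*_\xi(P_n)$.
\item If $T$ has finitely many fixed points on $P_n$, then $H^j_c(B,\IC)$ is a subquotient of $\IH^j(P_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a $T$-equivariant projective resolution $\pi:Y\to P_n$, and put $Z=Y^T\cap\pi^{-1}(\xi)$. The Bia{\l}ynicki-Birula decomposition \cite{BB} filters $Y$ by closed subsets whose differences are affine space bundles over the components of $Y^T$. So $\pi^{-1}(B)$ is filtered by affine space bundles over open and closed subsets which partition $Z$. In particular
\begin{equation}\label{bb}
\dim H^*_c(\pi^{-1}(B))\le\dim H^*(Z).
\end{equation}

(1) Let $S\subset P_n$ be invariant and locally closed, and let $K$ be an equivariant complex. The equivariant cohomology $H^j_{c,T}(S,K)$ is computed on the bundle $S\times^T(\CC^{M+1}\setminus 0)$ over $\PP^M$, with $M\gg j$. Filtering $\PP^M$ by linear subspaces gives a spectral sequence which starts from $H^*_c(S,K)\otimes H^*(\PP^M)$ and converges to it. For fixed $j\gg0$ put
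$$
H^\infty(S,K)=H^j_{c,T}(S,K)\oplus H^{j+1}_{c,T}(S,K).
$$
The spectral sequence gives
\begin{equation}\label{smith}
\dim H^\infty(S,K)\le\dim H^*_c(S,K).
\end{equation}
For $K=\IC$ it is a spectral sequence of mixed Hodge structures. So every simple Hodge structure occurring on the left of \eqref{smith} occurs on the right, and the converse holds if the dimensions are equal.

By the localization theorem \cite[\S 6]{GKM}, restriction to the fixed locus is an isomorphism on equivariant cohomology in high degrees. Applied to $\pi^{-1}(B)$, it gives $\dim H^\infty(B,R\pi_*\QQ_Y)=\dim H^*(Z)$. By \eqref{bb}, equality holds in \eqref{smith} for $S=B$ and $K=R\pi_*\QQ_Y$. It therefore holds for each equivariant direct summand of this complex, and $\IC$ is one by the equivariant decomposition theorem \cite{BL}. Thus a simple Hodge structure occurring in $H^*_c(B,\IC)$ occurs in $H^\infty(B,\IC)$. Localization identifies this group with $H^\infty(\{\xi\},\IC)$, so the Hodge structure occurs in $\IH^*_\xi(P_n)$.

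(2) In this case $Z$ is a union of components of $Y^T$, so it is smooth and projective. Hence $H^j_c(\pi^{-1}(B))$ is pure of weight $j$, and so is its summand $H^j_c(B,\IC)$. Since $P_n$ embeds equivariantly in a projective space, it has a filtration by closed subsets whose differences are the attracting sets of the fixed points. By purity, all connecting maps in the resulting long exact sequences vanish.
\end{proof}

\begin{remark}\label{lex}
For the action with weights $(1,1)$, the attracting set of $\xi$ is $B_\xi$. For the weights $(w,w+1)$ with $w\gg n$, the fixed points are the monomial ideals. The limit of an ideal is then its initial ideal, with monomials ordered first by degree and then by the exponent of $y$. If $I_\xi$ is a lex-segment ideal, each of its graded pieces is spanned by the smallest monomials of that degree. So no other homogeneous ideal has initial ideal $I_\xi$. Hence $B_\xi$ is also the attracting set of $\xi$ for the second action, that is, a Gr\"obner cell of $P_n$.
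\end{remark}

\begin{proof}[Proof of Theorem A, assuming Theorem B]
Let the ground field be $\CC$ in (1) and $\Qbar$ in (2). Among all irreducible smooth projective $X$ over this field and all $k$ such that $V$ occurs in $H^k(X)$, choose a pair with $k$ minimal. After twisting we have $V\subset H^k(X)$.

For large $n$, Theorem B gives an open subset $U\subset B_\xi$ which is also a dense open subset of $X\times\PP^N$, defined over the ground field. The kernel of $H^k(X\times\PP^N)\to H^k(U)$ is a sum of images of groups $H^{k-2c}(X')(-c)$, where $X'$ resolves a component of the complement of codimension $c\geq1$ \cite[Cor. 8.2.8]{Deligne}. By minimality of $k$, the structure $V$ injects into $H^k(U)$.

By Lemma \ref{pure}, $V$ occurs in $H^*_c(B_\xi,\IC)$. The local assertions follow from Lemma \ref{local}(1), and the global one from Lemma \ref{local}(2) and Remark \ref{lex}.
\end{proof}

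\section{Constructing punctual subschemes from line arrangements}

In this section we construct a variety $\Ec^\circ$ and a morphism $\Phi:\Ec^\circ\to B_\xi$. We start with the arrangements, viewing lines as graphs of functions of a variable $s$.

\begin{definition}
An \emph{arrangement} consists of numbers $s_1,\dots,s_k$ and polynomials $\lambda_1,\dots,\lambda_l\in\CC[s]$ of degree one. We write $s_{k+\mu}$ for the root of $\lambda_\mu$, and we require $s_1,\dots,s_{k+l}$ to be distinct. The first $k_0\le k$ of the numbers are declared \emph{frozen}. An \emph{incidence} is a triple $(\mu,\nu,j)$ with $\mu\ne\nu$, $j\le k$ and $\lambda_\mu(s_j)=\lambda_\nu(s_j)$. The \emph{realization space} $\Ac$ is the variety of all arrangements with the same $k$, $l$, frozen numbers and set of incidences.
\end{definition}

The next lemma is von Staudt's construction in the form that we need.

\begin{lemma}\label{staudt}
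For every irreducible variety $X$ there is an arrangement, with $k$ odd, such that an open subset of $\Ac$ is isomorphic to a dense open subset of $X\times\CC^{N'}$ for some $N'$. If $X$ is defined over $\Qbar$, we can take $k_0=0$ and the isomorphism defined over $\Qbar$.
\end{lemma}

\begin{proof}
Assume that $X$ is affine. If $X$ is defined over a number field, we view it as a $\QQ$-scheme. This exhibits $X$ as a connected component of a variety defined by equations with integer coefficients. In either case, break the equations into single additions and multiplications. We obtain a finite set $\Sigma$ of regular functions on $X$, and a subset $\Sigma_0\ni0,1$ of constants, such that $X$ is a connected component of the subvariety $X_\Sigma\subset\CC^\Sigma$ defined by
$$
z_a=a\ \ (a\in\Sigma_0),\qquad z_a+z_b=z_{a+b},\qquad z_az_b=z_{ab}.
$$
Here a relation is imposed whenever its three indices lie in $\Sigma$. Over $\Qbar$ we have $\Sigma_0=\{0,1\}$.

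For the moment allow any distinct points of $\PP^1$ and any distinct sections of $\Oc_{\PP^1}(1)$ as an arrangement. Take the points $\Sigma\cup\{\infty\}$ and the set of lines $\{a,\ as,\ s+a\mid a\in\Sigma\}$, evaluated at a general point of $X$. Freeze $\Sigma_0\cup\{\infty\}$ in the complex case, and freeze nothing over $\Qbar$.

Let $H$ be the group of simultaneous transformations $\lambda\mapsto c\lambda+\lambda'$ of the lines in the complex case, and its enlargement $\mathrm{GL}_2\ltimes\CC^2$ by changes of coordinates over $\Qbar$. In both cases $H$ is a rational variety. For each realization, a unique element of $H$ puts the points labeled $0,1,\infty$ and the lines labeled $0,s$ in their standard positions.

In such a normalized realization let $z_a$ be the point labeled $a$. The incidences determine the lines as follows.
\begin{itemize}
\item The line labeled $a$ meets $0$ over $\infty$ and $s$ over $z_a$, so it is the constant $z_a$.
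\item The line labeled $as$ meets $0$ over $0$ and $z_a$ over $1$, so it is $z_as$.
\item The line labeled $s+a$ meets $s$ over $\infty$ and $z_a$ over $0$, so it is $s+z_a$.
\end{itemize}
Over $z_b$, the last two lines meet the lines labeled $ab$ and $a+b$ respectively, when these exist. This gives the equations of $X_\Sigma$. So the normalized realizations form a locally closed subvariety of $X_\Sigma$ containing a dense open subset $X^\circ$ of $X$. Thus $H\times X^\circ$ is open in the realization space.

After a general change of the coordinate $s$, the remaining requirements in the definition of an arrangement hold on a dense open subset of $H\times X^\circ$. To make $k$ odd, add if necessary one unfrozen number with no incidences.
\end{proof}

Now fix a realization space $\Ac$, and put $p_\mu(s)=\lambda_\mu(s)\prod_{j\le k}(s-s_j)$. Let $\Cc$ be the variety of points of $\Ac$ together with nonzero numbers $\rho_j$, for $k_0<j\le k+l$, such that $\rho_j\ne p_\mu'(s_j)$ for all $\mu$. To a point of $\Cc$ we attach $r=k+2l$ polynomials:
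\begin{equation}\label{curves}
\begin{aligned}
f_j&=y-s_jx &&(1\le j\le k_0),\\
f_j&=x^2-\rho_j(y-s_jx) &&(k_0<j\le k+l),\\
f_{k+l+\mu}&=x^{k+2}-x^{k+1}p_\mu(y/x) &&(1\le\mu\le l).
\end{aligned}
\end{equation}
Let $C_i\subset\PP^2$ be the curve defined by $f_i$, with degree $d_i$ and arithmetic genus $g_i$. The first $k+l$ curves are smooth, and we call them \emph{markers}. Each of the others is irreducible of degree $k+2$ with multiplicity $k+1$ at the origin, so it is rational and smooth elsewhere. We put
$$
F_i=f_1\cdots f_i,\qquad D_i=\deg F_i,\qquad F=F_r.
$$
The top degree form $T_i$ of $F_i$ does not depend on the point of $\Cc$. If $k_0=0$ it is a power of $x$.

Up to a constant factor we have $F=\prod_{b=1}^\beta(y-\varphi_b)$ with $\varphi_b\in x\CC[[x]]$. We call the factors \emph{branches}. The curve $C_{k+l+\mu}$ has one branch for each root $s_j$ of $p_\mu$, obtained by solving $p_\mu(y/x)=x$:
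\begin{equation}\label{branch}
\varphi=s_jx+\frac{x^2}{p_\mu'(s_j)}-\frac{p_\mu''(s_j)\,x^3}{2p_\mu'(s_j)^3}+\cdots.
\end{equation}
For $j\le k$, the difference $p_\mu-p_\nu$ vanishes at $s_j$ to order exactly $2$ if $(\mu,\nu,j)$ is an incidence, and to order $1$ otherwise. Therefore
\begin{equation}\label{contact}
\varphi_b-\varphi_{b'}=x^{c(b,b')}\cdot(\text{unit}),
\end{equation}
where $c(b,b')$ is constant on $\Cc$. It is $1$ for branches with different tangents, $3$ for the two branches belonging to an incidence, and $2$ otherwise.

Next we choose an integer $a_b$ for each branch. Let $m_i$ be the sum of the $a_b$ over the branches of $C_i$, and put
$$
n_i=m_{i+1}+\dots+m_r,\qquad n=n_0,\qquad e_i=D_i+n_i.
$$
We require the $a_b$ to be distinct and at least $3\beta$, and for $1\le i\le r$ we require
\begin{equation}\label{growth}
m_i>2d_ie_i^2,\qquad m_i\equiv 1-g_i \pmod{d_i}.
\end{equation}
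Such integers can be chosen by descending induction on $i$. If $k$ is odd, then every sufficiently large $n$ is obtained. Indeed $d_1\le2$ and $m_1$ is chosen last, while $d_r$ is odd, so that $m_r$ can be given either parity.

Define integers $t_i=D_{i-1}+(m_i+g_i-1)/d_i$, and put $t_0=\infty$ and $t_{r+1}=-\infty$. From \eqref{growth} we get
\begin{equation}\label{ranges}
t_{i+1}<e_i<2e_i^2\le t_i\qquad(1\le i\le r).
\end{equation}
Let $I_\xi$ be the homogeneous ideal whose degree $e$ part consists of the multiples of $T_i$ when $t_{i+1}<e\le t_i$. It is a lex-segment ideal if $k_0=0$. Lemma \ref{leading} will show that it has colength $n$.

Let $\gamma_b=\sum_{b'<b}c(b,b')$. We call a tuple $(u_b)$ of invertible power series in $x$ \emph{normalized} if $u_1=1$ and $u_b$ is a polynomial of degree less than $\gamma_b$ for $b\ge2$. Let $\Ec$ be the product of $\Cc$ with the variety of normalized tuples. It is an open subset of the product of $\Ac$ with an affine space, and it does not depend on the $a_b$.

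\begin{lemma}\label{family}
Take a point of $\Cc$ with values in a Noetherian $\CC$-algebra $A$, and put $\Lambda=A[[x,y]]/(F)$.
\begin{enumerate}
\item For any units $u_b\in A[[x]]$ there is a unique $G\in\Lambda$ with $G(x,\varphi_b)=x^{a_b}u_b$ for all $b$. The ring $\Lambda/(G)$ is a quotient of $A[x,y]$ and is free of rank $n$ over $A$.
\item The ideal $(G)\subset\Lambda$ arises from exactly one normalized tuple.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements $\psi_b=\prod_{b'<b}(y-\varphi_{b'})$ form a basis of $\Lambda$ over $A[[x]]$. Each $\psi_b$ vanishes on the earlier branches, and by \eqref{contact} it restricts to $x^{\gamma_b}$ times a unit on the branch $b$. So an element of $\Lambda$ is determined by its restrictions to the branches. Lagrange interpolation in $y$ produces $G$, because the denominators divide $x^{3\beta}$.

The ideals $(\psi_b)$ filter $\Lambda$ with quotients $A[[x,y]]/(y-\varphi_b)$, on which $G$ acts injectively. So $\Lambda/(G)$ is filtered with quotients $A[[x]]/(x^{a_b})$. It is therefore free of rank $n$, and $x,y$ are nilpotent in it. This proves (1).

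The generator $G$ of $(G)$ is unique up to a unit of $\Lambda$, and we can first arrange that $u_1=1$. For $b\ge2$, the units of $\Lambda$ equal to $1$ on all earlier branches restrict on the branch $b$ to exactly the group $1+x^{\gamma_b}A[[x]]$. So the $u_b$ can be normalized successively, and in only one way.
\end{proof}

Lemma \ref{family} gives a morphism $\Phi:\Ec\to P_n$. It sends a point of $\Ec$ to the subscheme defined by $(F,G)\subset\CC[[x,y]]$. Write $\sigma(e)=\binom{e+2}{2}$ for the dimension of the space of ternary forms of degree $e$. We identify polynomials with their homogenizations.

\begin{lemma}\label{leading}
There is an open subset $\Ec^\circ\subset\Ec$, surjecting onto $\Cc$, with $\Phi(\Ec^\circ)\subset B_\xi$. If $\eta\in\Phi(\Ec^\circ)$, $t_{i+1}<e\le t_i$ and $e\ge D_i$, then $H^0(\PP^2,\Ic_\eta(e))$ consists of multiples of $F_i$ and has dimension $\sigma(e-D_i)-n_i$.
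\end{lemma}

\begin{proof}
Fix a point of $\Ec$ with image $\eta$. Let $\Jc_i\subset\Oc_{\PP^2}$ be the ideal sheaf of the length $n_i$ subscheme at the origin defined by $(f_{i+1}\cdots f_r,G)$. Thus $\Jc_0=\Ic_\eta$ and $\Jc_r=\Oc_{\PP^2}$. Let $Z_i$ be the Cartier divisor of degree $m_i$ on $C_i$ which is supported at the origin and has local equation $G$. Put $L_i=\Oc_{C_i}(-Z_i)\otimes\Oc_{\PP^2}(-D_{i-1})$. Since $f_i,G$ is a regular sequence, we have exact sequences
\begin{equation}\label{layers}
0\to\Jc_i(-D_i)\xrightarrow{\ f_i\ }\Jc_{i-1}(-D_{i-1})\to L_i\to0.
\end{equation}
By the definition of $t_i$ we have $\chi(L_i(t_i))=0$. Let $\Ec^\circ$ be the open set where $H^0(L_i(t_i))=0$ for all $i$.

Fix a point of $\Cc$. The integral curve $C_i$ carries a line bundle with $\chi=0$ and no sections: start with one of large degree and subtract general smooth points. As $C_i$ is rational and smooth away from the origin, $\operatorname{Pic}^0(C_i)$ is a quotient of the product of the groups $\CC[[x]]^*$ over its branches. So by varying the units $u_b$ on these branches we can make $L_i$ any line bundle of its degree. The choices for different $i$ are independent, and normalizing the tuple does not change the ideal. Hence $\Ec^\circ$ surjects onto $\Cc$.

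On $\Ec^\circ$ we have $H^0(L_i(e))=0$ for $e\le t_i$ and $H^1(L_i(e))=0$ for $e\ge t_i$. For $t_{i+1}<e\le t_i$, the sequences \eqref{layers} now give
$$
H^0(\Ic_\eta(e))=F_i\cdot H^0(\Jc_i(e-D_i)),\qquad H^1(\Jc_i(e-D_i))=H^1(\Jc_i(e-D_i-1))=0.
$$
The first vanishing gives the stated dimension. By the second, $H^0(\Jc_i(e-D_i))$ restricts onto the space of all forms of degree $e-D_i$ on the line at infinity. So the top forms of degree $e$ in $I_\eta$ are exactly the multiples of $T_i$.
\end{proof}

\section{Computing the attracting set near these subschemes}

In this section we prove Theorem B. The main point is that the subschemes just constructed have no other deformations inside $B_\xi$.

\begin{proposition}\label{open}
The morphism $\Phi:\Ec^\circ\to B_\xi$ is an open immersion.
\end{proposition}

We first recover the curves from the subscheme. The existence of the common factors below is a case of a theorem of Davis \cite{Davis}. Our numerical assumptions allow a short direct proof.

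\begin{lemma}\label{gcd}
For every $\eta\in B_\xi$ and $1\le i\le r$, the greatest common divisor of $H^0(\Ic_\eta(e_i))$ has degree $D_i$, and it can be scaled to a polynomial $F_i(\eta)$ with top form $T_i$. Moreover $F_i(\eta)=f_1(\eta)\cdots f_i(\eta)$ for polynomials $f_i(\eta)$ whose coefficients are regular functions on $B_\xi$. On $\Phi(\Ec^\circ)$ these are the polynomials \eqref{curves}.
\end{lemma}

\begin{proof}
Write $V_e=H^0(\Ic_\eta(e))$. Its dimension depends only on $\xi$. By Lemma \ref{leading} and \eqref{ranges},
$$
\dim V_e=\sigma(e-D_i)-n_i\qquad(e_i\le e\le2e_i^2).
$$
Let $P$ be the greatest common divisor of $V_{e_i}$, and let $\delta$ be its degree. Since $\dim V_{e_i}=\sigma(n_i-1)+1$, we have $e_i-\delta\ge n_i$, that is, $\delta\le D_i$.

Suppose $\delta<D_i$. Then $P^{-1}V_{e_i}$ contains two coprime forms. They generate an ideal of codimension at most $e_i^2$ in every degree. For $e=2e_i^2$ we obtain
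$$
\dim V_e\ge\sigma(e-\delta)-e_i^2\ge\sigma(e-D_i)+(e-D_i+2)-e_i^2>\sigma(e-D_i),
$$
a contradiction. So $\delta=D_i$. The restriction of $V_{e_i}$ to the line at infinity consists of all multiples of $T_i$. Hence $P$ restricts to a nonzero constant times $T_i$.

To prove regularity, consider the multiplication map $(P,V')\mapsto PV'$. Here $P$ lies in the projective space of forms of degree $D_i$, and $V'$ lies in the Grassmannian of subspaces of forms of degree $n_i$ of the appropriate dimension. Restrict this map over the open set of subspaces with no common factor of degree greater than $D_i$. There it is proper and injective.

It is also unramified there. If a first order variation $\dot P$ of $P$ is part of a tangent vector mapping to zero, then $P$ divides $\dot Pv$ for all $v\in V'$. So $\dot P$ is proportional to $P$, and then the variation of $V'$ is zero as well. Thus the map is a closed immersion over this open set. As $B_\xi$ is reduced, $\eta\mapsto V_{e_i}$ is a morphism and factors through it. So $F_i(\eta)$ is regular in $\eta$.

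Since $e_{i-1}\ge e_i$, the polynomial $F_{i-1}(\eta)$ divides $F_i(\eta)$. The quotient is regular in $\eta$ by the division algorithm, as the top form of the divisor is fixed. The last assertion follows from Lemma \ref{leading}.
\end{proof}

\begin{lemma}\label{power}
Let $A$ be a reduced local ring. If $v\in A[[x]]$ divides a power of $x$, then $v$ is $x^c$ times a unit, where $c$ is the order of $v$ over the residue field.
\end{lemma}

\begin{proof}
Modulo any prime of $A$, the lowest nonzero coefficient of $v$ divides $1$. It is therefore the coefficient of $x^c$. So the earlier coefficients lie in every prime, and they vanish.
\end{proof}

\begin{proof}[Proof of Proposition \ref{open}]
By Lemmas \ref{gcd} and \ref{family}(2), $\Phi$ is injective on $\Ec^\circ$. Let $\eta$ be a point of its image, and let $A$ be the local ring of $B_\xi$ at $\eta$, which is reduced. We will lift $\Spec A\to B_\xi$ to $\Ec^\circ$. The lift extends to a section of $\Phi$ over a neighborhood of $\eta$. As $\Phi$ is injective and $\Ec^\circ$ is reduced, this section is inverse to $\Phi$ over that neighborhood, which proves the proposition.

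\emph{Step 1. Equations for the universal family.} The universal family gives a quotient $Q$ of $A[x,y]$ which is free of rank $n$. The elements $x,y$ are nilpotent in $Q$, so $Q$ is a quotient of $A[[x,y]]$. Lemma \ref{gcd} gives polynomials $f_i\in A[x,y]$. Their product $F$ is zero in $Q$, because $e_r=D_r$. Lift the second generator of the ideal of $\eta$ to an element $G\in A[[x,y]]$ which is zero in $Q$. By flatness and Nakayama's lemma,
$$
Q=A[[x,y]]/(F,G).
$$

Let $f$ be any nonunit factor of $F$ in $A[[x,y]]$. Over the residue field, $f,G$ is a regular sequence, and we let $m(f)$ be its colength. The ring $A[[x,y]]/(f,G)$ is flat over $A$ by \cite[Cor. to Thm. 22.5]{Matsumura}, and it is a quotient of $Q$. So it is free of rank $m(f)$, and $x,y$ act nilpotently on it. Since $A$ is reduced, we conclude that
\begin{equation}\label{key}
f(0,0)=0\qquad\text{and}\qquad x^{m(f)}\in(f,G).
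\end{equation}

\emph{Step 2. Orders of contact are constant.} Suppose that $y-\varphi$ is a factor of $F$ with $\varphi\in xA[[x]]$, and put $a=m(y-\varphi)$. By \eqref{key} and Lemma \ref{power}, $G(x,\varphi)$ is $x^a$ times a unit. Let $f$ be another factor, with $m(f)<a$. Substituting $y=\varphi$ in \eqref{key} gives
$$
x^{m(f)}\in\big(f(x,\varphi),\,x^a\big).
$$
As $a>m(f)$, it follows that $f(x,\varphi)$ divides $x^{m(f)}$. By Lemma \ref{power},
\begin{equation}\label{rigid}
f(x,\varphi)=x^c\cdot(\text{unit}),\quad\text{where $c$ is the order over the residue field.}
\end{equation}

\emph{Step 3. The curves keep their form.} Each $f_i$ has the prescribed top form and vanishes at the origin. So the markers have the form \eqref{curves} with $s_j,\rho_j\in A$, and the frozen numbers are unchanged.

Let $f=f_{k+l+\mu}$. For each $j\in\{1,\dots,k,k+\mu\}$, write the marker $f_j=0$ as $y=\varphi=s_jx+\cdots$. We have $m_j>m(f)$ by \eqref{growth}. Over the residue field $f(x,\varphi)$ has order $k+2$, by \eqref{contact}. So \eqref{rigid} shows that $x^{k+2}$ divides $f(x,\varphi)$ over $A$.

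Let $d\le k+1$, and suppose that the homogeneous parts of $f$ of degree less than $d$ vanish. Then the part of degree $d$ vanishes at the $k+1$ points $(1,s_j)$. The differences of these $s_j$ are units. By induction, the parts of degree at most $k$ all vanish, and the part of degree $k+1$ is a multiple of $\prod_j(y-s_jx)$. Hence $f$ has the form \eqref{curves}, for a polynomial $\lambda_\mu\in A[s]$ of degree one with root $s_{k+\mu}$.

\emph{Step 4. The incidences persist.} All the branches $y-\varphi_b$ are now defined over $A$, and \eqref{branch} holds over $A$. The integers $m(y-\varphi_b)=a_b$ are distinct, so \eqref{rigid} applies to every pair of branches. In particular, the two branches belonging to an incidence $(\mu,\nu,j)$ agree modulo $x^3$. By \eqref{branch} this says that $p_\mu'(s_j)=p_\nu'(s_j)$, and so $\lambda_\mu(s_j)=\lambda_\nu(s_j)$ in $A$.

The other conditions defining $\Cc$ are open, so we have an $A$-point of $\Cc$. By Step 2, $G(x,\varphi_b)$ is $x^{a_b}$ times a unit for every $b$. Lemma \ref{family}(2) now gives an $A$-point of $\Ec$ which induces $Q$. Its closed point is the given point of $\Ec^\circ$, so it is the required lift.
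\end{proof}

\begin{proof}[Proof of Theorem B]
Take the arrangement given by Lemma \ref{staudt}. As $k$ is odd, the construction applies for all sufficiently large $n$. The variety $\Ec^\circ$ is open in the product of $\Ac$ with an affine space of dimension independent of $n$, and it surjects onto $\Ac$. By Proposition \ref{open} it is also open in $B_\xi$. If $k_0=0$, then $I_\xi$ is a lex-segment ideal, and $\Ac$, $\Ec^\circ$ and $\Phi$ are defined over $\QQ$.
\end{proof}

Proposition \ref{open} also gives Murphy's law, in its reduced form, for Gr\"obner cells.

\begin{corollary}
Every singularity of a variety defined over $\Qbar$ occurs, up to smooth factors, on the Gr\"obner cell $B_\xi\subset P_n$ of some lex-segment ideal.
\end{corollary}

\begin{proof}
We use Mn\"ev's theorem in the form \cite[Thm. I.14]{Lafforgue}. For every affine scheme $X$ of finite type over $\ZZ$, there is a rank $3$ matroid whose space of realizations in $\PP^2$ is a $\mathrm{PGL}_3$-torsor over an open subset of some $X\times\mathbb A^{N'}$ which surjects onto $X$. As in Lemma \ref{staudt}, the reduced complex fibers of such $X$ have all the required singularities.

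Dualize to obtain lines, and discard repeated lines. In general affine coordinates, take $s_1,\dots,s_k$ to be the first coordinates of all the intersection points, with $k_0=0$. Then $\Ac$ is an open subset of the reduced space of realizations, and it meets every $\mathrm{PGL}_3$-orbit. So $\Ec^\circ\to(X_\CC)_{\mathrm{red}}$ is smooth and surjective.
\end{proof}

\section{Computing the normalization at subschemes of the cuspidal cubic}

In this section we prove Theorem C. Give $x$ and $y$ the weights $2$ and $3$. For $i=0,2,3,\dots$, let $\omega_i$ be the unique monomial of weight $i$ in which the exponent of $y$ is at most $1$. Then $I_\xi=(y^2-x^3,\omega_n)$, and
$$
\Oc_\xi=\CC[t^2,t^3]/(t^n)\quad\text{has basis}\quad 1,t^2,t^3,\dots,t^{n-1},t^{n+1}.
$$
An ideal has $I_\xi$ as its ideal of top weight forms if and only if it is generated by polynomials
$$
f=y^2+a_1xy+a_3y-x^3-a_2x^2-a_4x-a_6,\qquad g=\omega_n+\sum_{i<n}c_i\omega_i.
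$$
These generators are unique. So such ideals form an affine space $H\subset\Hnc$ of dimension $n+4$. Let $R=H\cap P_n$, with its reduced structure.

\begin{lemma}\label{slice}
The analytic germ of $P_n$ at $\xi$ is isomorphic to that of $\CC^{n-4}\times R$ at $(0,\xi)$.
\end{lemma}

\begin{proof}
Evaluation on the two generators identifies $T_\xi\Hnc=\Hom(I_\xi,\Oc_\xi)$ with $\Oc_\xi^{\oplus2}$. A complement to $T_\xi H$ is spanned by $(0,t^{n+1})$ and the vectors $(t^i,0)$ with $i\ge6$.

As in \cite{BS}, a vector field $v$ gives the tangent vector $h\mapsto v(h)$. The field $2y\partial_x+3x^2\partial_y$ gives $(0,nt^{n+1})$. For $j\ge3$, the field $\omega_j\partial_y$ gives $(2t^{j+3},0)$ modulo $(0,t^{n+1})$. So we can choose vector fields $v_1,\dots,v_{n-4}$, vanishing at the origin, which give a basis of the complement.

Their local flows act holomorphically on the germ of $\Hnc$ at $\xi$ and preserve $P_n$. The map
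$$
\CC^{n-4}\times H\to\Hnc,\qquad(\tau,\eta)\mapsto\exp(\tau_1v_1)\cdots\exp(\tau_{n-4}v_{n-4})\,\eta
$$
is defined near $(0,\xi)$ and has invertible derivative there. The preimage of $P_n$ is $\CC^{n-4}\times R$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The substitutions $y\mapsto y+cx$ show that $R\cong\CC\times R'$, where $R'$ is the locus $a_1=0$. Weighted scaling contracts $R'$ to $\xi$. As $P_n$ has pure dimension $n-1$, Lemma \ref{slice} shows that $R'$ has pure dimension $2$.

The two Weierstrass invariants of the cubic $f=0$ define a graded morphism
$$
\kappa:R'\to\CC^2=\Spec M_*(\mathrm{SL}_2(\ZZ)).
$$
At a point of $\kappa^{-1}(0)$, the cubic is parametrized by $(x_0+t^2,y_0+t^3)$. The function $g$ pulls back to a monic polynomial of degree $n$ with a single root and no linear term, hence to $t^n$. So $x_0=y_0=0$, and the point is $\xi$. Therefore $\kappa$ is finite. In particular, the locus $R^\circ\subset R'$ where the cubic is smooth is dense.

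At a point of $R^\circ$, the divisor of $g$ on the cubic is $n\cdot p-n\cdot\infty$, where $p$ is the origin. So $p$ is a nonzero $n$-torsion point. Conversely, given a smooth cubic in short Weierstrass form and a nonzero $n$-torsion point, a unique translation moves the point to the origin. The function $g$ then exists and is unique. Thus $R^\circ$ is the finite \'etale cover of the complement of the discriminant $\Delta=0$ which parametrizes nonzero $n$-torsion points.

The components $R_m^\circ$ of this cover are indexed by the exact order $m>1$ of the point. The coordinate ring of $R^\circ_m$ is $M_*(\Gamma_1(m))[\Delta^{-1}]$. An element of this ring is integral over $M_*(\mathrm{SL}_2(\ZZ))$ exactly when it is holomorphic at the cusps. As $\kappa$ is finite, the normalization of $R'$ is
$$
\coprod_{m\mid n,\ m>1}\Spec M_*(\Gamma_1(m)).
$$
Each term has one point over $\xi$, namely its vertex. With Lemma \ref{slice}, this proves the description of the branches.

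For the last assertion let $\CC^*$ act with weights $(2w,3w+1)$, where $w\gg n$. The fixed points are the monomial ideals. Let $B\subset P_n$ be the attracting set containing $\xi$. For every ideal in $B$, the ideal of top weight forms has the same Hilbert function as $I_\xi$. It contains a unique element $y^2-cx^3$, and $c$ is a regular function on $B$. A graded ideal of $\CC[t^2,t^3]$ is determined by its Hilbert function, so the locus $c=1$ is $R$. Ordinary scaling then identifies the open set $c\neq0$ with $\CC^*\times R$.

Thus $U=\CC^*\times\CC\times R_n^\circ$ is a smooth open subset of $B$ of dimension $4$. It dominates $X_1(n)$, so $H^1(X_1(n))$ injects into $H^1(U)$. By Lemmas \ref{pure} and \ref{local}(2), $H^1(X_1(n))(-3)$ is a subquotient of $\IH^7(P_n)$. It is a summand because $\IH^7(P_n)$ is pure and polarizable.
\end{proof}

We finish with the consequences for resolutions of $P_n$.

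\begin{corollary}
Let $n=11$ or $n\ge13$. Then the normalization of $P_n$ fails to have rational singularities in codimension two. Moreover, every irreducible projective variety $Y$ with a surjective morphism to $P_n$ has $\IH^7(Y)\ne0$. In particular, no projective resolution of $P_n$ is paved by affine spaces.
\end{corollary}

\begin{proof}
For these $n$ the curve $X_1(n)$ has positive genus \cite[\S 3.9]{DS}. It is the exceptional curve of the weighted blow-up of the vertex of $\Spec M_*(\Gamma_1(n))$, whereas all exceptional curves over a rational surface singularity are rational. By the decomposition theorem, $\IH^7(P_n)$ is a summand of $\IH^7(Y)$ (see \cite[Cor. 1.10]{Weber}). A smooth projective variety paved by affine spaces has no odd cohomology.
\end{proof}

\begin{corollary}
Let $V$ and $X$ be as in Theorem A. For all sufficiently large $n$ there is a point $\xi\in P_n$ such that $V$ occurs in $H^*(\pi^{-1}(\xi))$ for every resolution $\pi:Y\to P_n$. If $X$ is defined over $\Qbar$, then $V$ also occurs in $H^*(Y)$.
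\end{corollary}

\begin{proof}
This follows from Theorem A, since $\IC$ is a direct summand of $R\pi_*\QQ_Y$.
\end{proof}

\end{document}
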